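# Invariant subspaces of index one in Bergman spaces are singly generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every invariant subspace of index one in the Bergman space $A^p_\alpha$ is generated by one function, for all $0<p<\infty$ and $\alpha>-1$. The generator can be chosen to be a bounded divisor of the subspace. We deduce that every such subspace is a strong limit of subspaces defined by finitely many zeros. The results hold for a larger class of weights, not necessarily radial. The generator is recovered from a solution of a weighted Gauss curvature equation with infinite boundary data, following the Kraus–Roth construction of Blaschke products with prescribed critical points.

## 1. Introduction

Write $y=y(z)=1-|z|^2$, and let $dA$ be normalized area measure on the unit disc $\mathbb D$. For $0<p<\infty$ and a positive continuous weight $w$, let $A^p(w)$ be the space of holomorphic functions with
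$$\|f\|^p=\int_{\mathbb D}|f|^pw\,dA<\infty .$$
The weight $(\alpha+1)y^\alpha$ gives $A^p_\alpha$, and $A^p=A^p_0$.

A closed subspace $M$ is *invariant* if $zM\subset M$. Its *index* is $\dim M/zM$. We write $[f]$ for the invariant subspace generated by $f$. For a sequence $Z$, the *zero-based* subspace $I(Z)$ consists of the functions vanishing on $Z$, with multiplicities.

Nonzero subspaces of either kind have index one, but every index occurs in $A^2$ [ABFP]. So the most that can survive of Beurling's theorem on single generators is a positive answer to the following question.

> Is every invariant subspace of index one singly generated?

### Previous results

* **$p=2$, $-1<\alpha\le1$.** The answer is yes, because $M\ominus zM$ generates $M$. This is due to Aleman, Richter and Sundberg [ARS] for $\alpha=0$ and to Shimorin [S2] in the whole range. In these spaces Shimorin also proved approximate spectral synthesis: subspaces of index one are limits of subspaces $I(Z_n)$ with $Z_n$ finite [S1, S2].
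* **$p=2$, $\alpha>1$.** That approach fails. Completing work begun in [HZ], Lin, Xu and Yu [LXY] found, for every $\alpha>1$, a zero-based $M$ that is not generated by $M\ominus zM$. Lin, Lu and Zu [LLZ] proved *weak* approximate synthesis for $p=2$ and all radial weights. This approximates $M^\perp$ by the spaces $I(Z_n)^\perp$, but does not give norm approximation of the elements of $M$.
* **$p\ne2$, $\alpha=0$.** Hedenmalm's contractive zero divisors [H] were extended to $A^p$ in [DKSS]. By [ARS], a subspace of $A^p$ that is *assumed* to be singly generated is generated by its extremal function.
* **Nested subspaces.** In the unweighted setting, comparison of the divisors of nested subspaces, and its application to exact synthesis, go back to Hedenmalm, Jakobsson and Shimorin [HJS].
* **The space $A^2_1$.** Building on [KR] and [K], Ivrii [I1, I2] showed that the singly generated subspaces of $A^2_1$ correspond bijectively to inner functions modulo Möbius maps.

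To my knowledge, the question was open for every $p\neq2$, even without a weight, and for $p=2$, $\alpha>1$.

### New results

Call a positive continuous weight $w$ *admissible* if $\log(w/y^\alpha)$ is subharmonic for some $\alpha>-1$. This covers all standard weights. Up to equivalence of norms, it also covers all radial doubling weights (Section 7).

Throughout, $w$ is admissible, $0<p<\infty$, and $\mathcal A=A^p(w)\neq\{0\}$. The constants $C$, and those implied by $\lesssim$ and $\asymp$, depend only on $p$ and $\alpha$.

**Theorem A.** *Every invariant subspace of $\mathcal A$ of index one is singly generated.*

Combined with the result of [ARS] just quoted, this shows that **every invariant subspace of index one in $A^p$, $0<p<\infty$, is generated by its extremal function.**

Put $W_f=|f|^pwy$, and let $\langle X\rangle_r$ denote the mean of $X$ over $|z|=r$.

**Theorem B.** *To every invariant subspace $M$ of index one we can attach a generator $G_M$, with $\|G_M\|\asymp1$, and a bounded continuous function $\rho_M\ge0$, with the following properties.*

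1. *$M=\{F\in\mathcal A: F/G_M \text{ is holomorphic and } \langle W_F/\rho_M\rangle_r\to0 \text{ as } r\to1\}$. Moreover, $M\subset N$ if and only if $\rho_M\le\rho_N$.*
2. *If $F\in M$ and $q=F/G_M$, then $q(rz)G_M(z)\to F$ in $\mathcal A$ as $r\to1$.*
3. *If $M\subset N$ both have index one, then $\|FG_N/G_M\|\le C\|F\|$ for all $F\in M$.*
4. *If $w$ is radial and $\int w\,dA=1$, then $\|F/G_M\|\le C\|F\|$ for all $F\in M$. In this case $f/G_{[f]}$ is cyclic in $\mathcal A$ for every nonzero $f\in\mathcal A$.*

One cannot in general have a contractive divisor in (4). A contractive divisor of norm one in $M$ must be its extremal function, and by [LXY] the extremal function need not generate $M$.

**Theorem C.** *Let $M$ be an invariant subspace of index one.*

1. *If $M$ contains a nonzero zero-based subspace, then $M$ is zero-based.*
2. *There are finite sequences $Z_n$ such that $\operatorname{dist}(F,I(Z_n))\to0$ for every $F\in M$, and such that every locally uniform cluster point of a norm-bounded sequence $F_n\in I(Z_n)$ lies in $M$.*

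For $p=2$, part (2) says that the orthogonal projections onto $I(Z_n)$ converge strongly to the projection onto $M$. The proof also answers Ivrii's question [I1, §4] whether Shimorin's synthesis theorem can be obtained from the curvature equation.

### Method

Kraus and Roth [KR] encode the zeros of a holomorphic function $h$ in the equation $\Delta u=4|h|^2e^{2u}$. They solve it with constant boundary values and let the constant tend to infinity. They then recover a holomorphic map $\Phi:\mathbb D\to\mathbb D$ from their extension of Liouville's formula,
$$|h|^2e^{2u}=|\Phi'|^2/(1-|\Phi|^2)^2 .$$

We follow this scheme with $|h|^2$ replaced by $|h|^pw/y$. There is then no developing map $\Phi$. Section 3 provides substitutes for $\Phi'$ and $(1-|\Phi|^2)^2$, using a potential modelled on one of Luecking [L].

Some other ideas are borrowed. For $A^2_1$, the limiting solution of Section 2 is Ivrii's canonical solution. Dilating the quotient $F/G$ is a device used in [ARS] and [I2]. The averaging in Section 5 is modelled on Frostman's theorem and Rudin's generalization of it [Ru].

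## 2. The curvature equation

Put
$$\beta=\max(\alpha+1,2),\quad L=y^2\partial\bar\partial,\quad d\tau=\frac{dA}{y^2},\quad dm=\frac{dA}{y},\quad \varphi_a(z)=\frac{a-z}{1-\bar az}.$$
Both $L$ and $\tau$ are Möbius invariant. We have
$$\|f\|^p=\int W_f\,dm,\qquad L\log W_f\ge-\beta\quad(f\not\equiv0).$$
Differential relations are meant in the sense of distributions. We identify a function $X$ with the measure $X\,d\tau$, so that $L\log|z-a|^2=\delta_a$. A function with locally bounded Laplacian belongs to $C^1\cap W^{2,2}_{\rm loc}$.

Let $\mathbb D_r=\{|z|<r\}$ and $D(z,s)=\{a:|\varphi_z(a)|<s\}$. Arc length on $\mathbb T=\partial\mathbb D$ is normalized. We use the standard estimates for $D(z,s)$ and for integrals of powers of $|1-\bar az|$ from [HKZ]. Invariant subspaces are stable under multiplication by $H^\infty$, by bounded pointwise polynomial approximation.

Let $g(z,a)=-\log|\varphi_a(z)|^2$ and $\Gamma W(z)=\int g(z,a)W(a)\,d\tau(a)$. Suppose that $W\ge0$ is locally bounded and lies in $L^1(m)$. Then $\Gamma W$ is continuous and $L\Gamma W=-W$. Since $\langle g(\cdot,a)\rangle_r=-2\log\max(r,|a|)$,
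$$\langle\Gamma W\rangle_r\lesssim\int W\,dm\quad(r\ge\tfrac12),\qquad \lim_{r\to1}\langle\Gamma W\rangle_r=0. \tag{2.1}$$

We use two elementary facts repeatedly.

**(P)** If $d$ is continuous with values in $[-\infty,\infty)$ and $Ld\ge0$ on $\{d>0\}$, then $d^+$ is subharmonic. If, in addition, $d$ is defined on $\mathbb D$ and $\liminf_{r\to1}\langle d^+\rangle_r=0$, then $d\le0$.

**(E)** Let $\Omega\Subset\mathbb D$ be a disc or an annulus, and let $a\ge0$ and $b$ be continuous on $\overline\Omega$. Then $Lu=ae^u-b$ has a solution with any prescribed continuous boundary values.

For (E), let $u_0$ solve $Lu_0=-b$ with those boundary values, and let $\Gamma_\Omega$ be the Green operator of $\Omega$. Apply Schauder's theorem to $u\mapsto u_0-\Gamma_\Omega(ae^u)$ on $\{u\in C(\overline\Omega):u\le u_0\}$.

**Definition.** A *density* is a function $\rho=W_he^u$, where $h\not\equiv0$ is holomorphic in $\mathbb D$ and $u$ is a continuous real solution of
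$$Lu=W_he^u. \tag{2.2}$$
We write $Z(\rho)$ for the zero sequence of $h$.

For $p=2$ and $w=y$, equation (2.2) is the Kraus–Roth equation up to normalization. Two densities satisfy $L\log(\rho'/\rho)=\rho'-\rho$ on every open set where their zeros agree with multiplicity.

**Lemma 1.** *Every density satisfies $\rho\le\beta$.*

*Proof.* This is Ahlfors' argument. The function $v=\log(\rho/\beta)$ satisfies $Lv\ge\beta(e^v-1)$. On $\mathbb D_r$ put $x_r=2\log\frac{ry}{r^2-|z|^2}\ge0$. Then $Lx_r=2(e^{x_r}-1)\le\beta(e^{x_r}-1)$. So $(v-x_r)^+$ is subharmonic with compact support in $\mathbb D_r$, and hence vanishes. Let $r\to1$. ∎

**Lemma 2.** *For $0\ne f\in\mathcal A$ and $t>0$, there is a unique continuous solution $U_{f,t}$ of $LU=W_fe^U$ with*
$$\log t-t\,\Gamma W_f\le U_{f,t}\le\log t. \tag{2.3}$$
*If $0\neq F\in\mathcal A$, $|F|\le|f|$ and $t\le T$, then $U_{f,t}\le U_{F,T}$.*

*Proof.* Solve the equation on $\mathbb D_r$ with boundary value $\log t$. The maximum principle gives (2.3) there. These solutions and their Laplacians are locally uniformly bounded, so a subsequence converges to a solution as $r\to1$.

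The difference $d=U_{f,t}-U_{F,T}$ satisfies $Ld\ge0$ on $\{d>0\}$ and $d\le T\,\Gamma W_F$. So $d\le0$ by (P) and (2.1). The same argument gives uniqueness. ∎

By Lemmas 1 and 2, the densities $\rho_{f,t}=W_fe^{U_{f,t}}$ increase with $t$ to a bounded limit
$$\rho_f=\lim_{t\to\infty}\rho_{f,t}.$$

## 3. A substitute for Liouville's formula

For measurable $\sigma$ with $0\le\sigma\le\beta$, define
$$\kappa(z,a)=\frac{|z|^2y(a)^2}{|1-\bar az|^2},\qquad k_\sigma(z)=\int\kappa(z,a)\sigma(a)\,d\tau(a),$$
$$\psi_\sigma(z)=k_\sigma(z)+\int\big(\log|\varphi_a(z)|^2+1-|\varphi_a(z)|^2\big)\sigma(a)\,d\tau(a).$$
The bracket is nonpositive, and its integral against $d\tau(a)$ is
$$\int_0^1\frac{\log x+1-x}{(1-x)^2}\,dx=-1.$$
Also $\partial\bar\partial\kappa(\cdot,a)=|\varphi_a'|^2=\partial\bar\partial|\varphi_a|^2$. Thus $\psi_\sigma$ is continuous, and
$$L\psi_\sigma=\sigma,\qquad k_\sigma-\beta\le\psi_\sigma\le k_\sigma. \tag{3.1}$$
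Both potentials are additive in $\sigma$. By dominated convergence, both converge pointwise when $\sigma$ does.

For $z=s\zeta$ with $\zeta\in\mathbb T$,
$$\partial_s\kappa(s\zeta,a)=\frac{2s\,y(a)^2\operatorname{Re}(1-\bar az)}{|1-\bar az|^4}\ge0. \tag{3.2}$$
So $k_\sigma$ increases along each radius, from $k_\sigma(0)=0$ to a limit $k_\sigma(\zeta)\in[0,\infty]$.

Moreover, $|\nabla k_\sigma(z)|\le2\beta\int|1-\bar az|^{-3}dA(a)\lesssim1/y(z)$. Hence $k_\sigma$ is Lipschitz in the hyperbolic metric, and there is $\gamma=\gamma(\beta)>0$ such that
$$e^{|k_\sigma(z)-k_\sigma(a)|}\lesssim(1-|\varphi_a(z)|^2)^{-\gamma}. \tag{3.3}$$
Fix this $\gamma$ and set
$$K(z,a)=\frac{y(z)^{\gamma+1}}{|1-\bar az|^{\gamma+2}}.$$

**Lemma 3.** *With $k=k_\sigma$, for all $a\in\mathbb D$,*
$$\int K(z,a)\sigma(z)e^{-k(z)}dm(z)\lesssim1,\qquad \int K(z,a)\sigma(z)e^{k(z)}dm(z)\lesssim e^{k(a)}.$$

*Proof.* By rotation, assume $0\le a<1$. Put $a'=1-(1-a)/8$. For $z\in\mathbb D$ let $d=|1-az|$ and
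$$J_z=[1-d/4,\,1-d/8]\subset[1/2,a'].$$
For $t\in J_z$ we have $|1-tz|\le d+|a-t|\le2d$ and $\operatorname{Re}(1-t\bar z)\ge1-t\ge d/8$. Therefore
$$\partial_t\kappa(t,z)\gtrsim y(z)^2/d^3,\qquad 1-|\varphi_t(z)|^2\gtrsim y(z)/d.$$
By (3.3) and (3.2),
$$\Big(\frac{y(z)}d\Big)^{\gamma+2}e^{\pm k(z)}\lesssim\int_{J_z}\partial_t\kappa(t,z)e^{\pm k(t)}dt\le\int_0^{a'}\partial_t\kappa(t,z)e^{\pm k(t)}dt.$$
Integrate against $\sigma(z)\,d\tau(z)$. The left side gives the integral to be estimated, and the right side gives $\int_0^{a'}k'(t)e^{\pm k(t)}dt$. With the minus sign this is at most $1$. With the plus sign it is at most $e^{k(a')}$, which is $\lesssim e^{k(a)}$ by (3.3). ∎

**Proposition 4.** *For every density $\rho$ there is a holomorphic function $G=G_\rho$, unique up to a unimodular constant, such that*
$$\rho=W_G\,e^{\psi_\rho}. \tag{3.4}$$
*Its zero sequence is $Z(\rho)$. For $\zeta\in\mathbb T$ and $0\le r<1$,*
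$$\int_r^1W_G(s\zeta)\frac{s\,ds}{1-s^2}\lesssim e^{-k_\rho(r\zeta)}-e^{-k_\rho(\zeta)}. \tag{3.5}$$
*In particular, $G\in\mathcal A$ and $\|G\|\lesssim1$.*

*Proof.* Write $\rho=W_he^u$. By (3.1), $u-\psi_\rho=\operatorname{Re}H$ for a holomorphic function $H$. Take $G=he^{H/p}$.

The function $\rho/y^\beta$ is log-subharmonic, so $\rho(z)\lesssim\int_{D(z,1/2)}\rho\,d\tau$. For $z=s\zeta$ and $a\in D(z,1/2)$, the expression (3.2) is $\gtrsim s/y(z)$. Hence
$$\frac{s\,\rho(s\zeta)}{1-s^2}\lesssim\partial_sk_\rho(s\zeta).$$
Since $W_G\le e^\beta\rho e^{-k_\rho}$, integration gives (3.5). ∎

**Lemma 5.** *Suppose that densities $\rho_n$ converge pointwise to $\rho\not\equiv0$. Then $\rho$ is a density. If either $\rho_n\le\rho$ for all $n$, or $k_\rho=\infty$ a.e. on $\mathbb T$, then $G_{\rho_n}\to G_\rho$ in $\mathcal A$ for a suitable choice of the unimodular constants.*

*Proof.* Put $G_n=G_{\rho_n}$. The functions $|G_n|^p=\rho_ne^{-\psi_{\rho_n}}/(wy)$ are locally uniformly bounded and converge pointwise. Choose $z_0$ with $\rho(z_0)>0$, and normalize so that $G_n(z_0)\ge0$. By Montel's theorem, $G_n$ converges locally uniformly to a function $G$ with $\rho=W_Ge^{\psi_\rho}$. Since $L\psi_\rho=\rho$, the limit $\rho$ is a density.

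Under either additional hypothesis, $k_{\rho_n}\le k_\rho$ a.e. on $\mathbb T$. So (3.5) gives
$$\limsup_n\int_{|z|>r}W_{G_n}\,dm\lesssim\int_{\mathbb T}\big(e^{-k_\rho(r\zeta)}-e^{-k_\rho(\zeta)}\big)\,|d\zeta|.$$
The right side tends to $0$ as $r\to1$, and norm convergence follows. ∎

**Corollary 6.** *For $0\ne f\in\mathcal A$, the function $\rho_f$ is a density with the same zeros as $f$, and $G_{\rho_f}\in[f]$.*

*Proof.* By (2.3) and (3.1), $|G_{\rho_{f,t}}|^p\le te^\beta|f|^p$. So $G_{\rho_{f,t}}\in fH^\infty\subset[f]$. Apply Lemma 5 and Hurwitz's theorem. ∎

## 4. The subspace attached to a density

**Lemma 7.** *Let $\rho$ be a density and $0\ne F\in\mathcal A$. The following are equivalent.*

1. *$\rho_F\le\rho$.*
2. *$W_F\le e\,\rho\,\Gamma W_F$.*
3. *$F$ vanishes on $Z(\rho)$, and $\langle W_F/\rho\rangle_r\to0$ as $r\to1$.*
4. *$F$ vanishes on $Z(\rho)$, and $\liminf_{r\to1}\langle(W_F/\rho)^\varepsilon\rangle_r=0$ for some $\varepsilon>0$.*

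*Proof.* Assume (1). By (2.3), $tW_Fe^{-t\Gamma W_F}\le\rho$ for all $t>0$. At the point $z$, take $t=1/\Gamma W_F(z)$ to get (2).

Condition (2) makes $W_F/\rho$ locally bounded, so (3) follows from (2.1). Clearly (3) implies (4).

Assume (4), and put $d=\log(\rho_{F,t}/\rho)$. On $\{d>0\}$ we have $Ld=\rho_{F,t}-\rho\ge0$. Also $d^+\le\varepsilon^{-1}(tW_F/\rho)^\varepsilon$. So $d\le0$ by (P). Letting $t\to\infty$ gives (1). ∎

Let $M(\rho)$ consist of $0$ and the functions satisfying these conditions. By (3), it is a linear space stable under multiplication by $z$. By (2) it is closed, because $F_n\to F$ in $\mathcal A$ implies $W_{F_n}\to W_F$ both locally uniformly and in $L^1(m)$.

The next proposition contains the main estimate.

**Proposition 8.** *Let $\rho$ be a density, $G=G_\rho$, $F\in M(\rho)$ and $q=F/G$.*

1. *$q(rz)G(z)\to F$ in $\mathcal A$ as $r\to1$. Hence $M(\rho)\subset[G_\rho]$.*
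2. *$\|qG_{\rho'}\|\lesssim\|F\|$ for every density $\rho'\ge\rho$.*

*Proof.* The function $q$ is holomorphic. Write $k=k_\rho$, $\psi=\psi_\rho$ and $Q(z)=\sup_{D(z,1/2)}|q|^p$. We first prove that
$$Q(z)e^{-jk(z)}\lesssim\int K(z,a)\,W_F(a)e^{-(j-1)k(a)}\,dm(a),\qquad j=1,2. \tag{4.1}$$

Fix $b\in\mathbb D$ and put
$$\chi(a)=\Big(\frac{y(b)}{|1-\bar ba|}\Big)^\gamma,\qquad V=|q|^pe^{-j\psi}\chi=\frac{W_F}{\rho}\,e^{-(j-1)\psi}\chi .$$
Here $\log\chi$ is harmonic, $\chi\le2^\gamma$ and $\chi(b)=1$. On $\{V>0\}$ we have $LV\ge V\,L\log V=-j\rho V$. Since $V\lesssim W_F/\rho$, we also have $\rho V\in L^1(m)$ and $\langle V\rangle_r\to0$.

Thus (P) applies to $V-j\Gamma(\rho V)$ and shows that it is nonpositive. At the point $b$ this reads
$$|q(b)|^pe^{-j\psi(b)}\le j\int g(b,a)\Big(\frac{y(b)}{|1-\bar ba|}\Big)^\gamma W_F(a)e^{-(j-1)\psi(a)}\,d\tau(a).$$
Integrate over $b\in D(z,3/4)$ against $d\tau(b)$. On this disc,
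$$y(b)\asymp y(z),\qquad |1-\bar ba|\asymp|1-\bar za|,\qquad \psi(b)=k(z)+O(1).$$
By Möbius invariance, which reduces both estimates to the case $z=0$,
$$Q(z)\lesssim\int_{D(z,3/4)}|q|^p\,d\tau,\qquad \int_{D(z,3/4)}g(b,a)\,d\tau(b)\lesssim\frac{y(z)y(a)}{|1-\bar az|^2}.$$
This proves (4.1).

*Proof of (1).* Multiply (4.1) with $j=2$ by $\rho e^k$, integrate, and use the second estimate of Lemma 3. We obtain
$$\int QW_G\,dm\lesssim\int Qe^{-2k}\,\rho e^{k}\,dm\lesssim\|F\|^p. \tag{4.2}$$
From (4.1) with $j=1$ and dominated convergence,
$$\langle Qe^{-k}\rangle_r\lesssim\int\Big(\frac{1-r^2}{1-r|a|}\Big)^{\gamma+1}W_F(a)\,dm(a)\longrightarrow0\qquad(r\to1). \tag{4.3}$$

If $|z|\le r$, then $|\varphi_z(rz)|\le r/(1+r+r^2)\le1/3$, so $|q(rz)|^p\le Q(z)$. By (4.2) and dominated convergence,
$$\int_{|z|\le r}|q(rz)-q(z)|^pW_G\,dm\to0.$$
If $z=s\zeta$ with $r<s<1$, then likewise $rz\in D(r\zeta,1/2)$, so $|q(rz)|^p\le Q(r\zeta)$. By (3.5) and (4.3),
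$$\int_{|z|>r}|q(rz)|^pW_G\,dm\lesssim\langle Qe^{-k}\rangle_r\to0.$$
Since also $\int_{|z|>r}W_F\,dm\to0$, part (1) follows.

*Proof of (2).* Put $\sigma=\rho'-\rho$, so that $0\le\sigma\le\beta$. Then
$$W_{qG_{\rho'}}=|q|^p(\rho+\sigma)e^{-\psi-\psi_\sigma}\lesssim W_F+Qe^{-k}\,\sigma e^{-k_\sigma}.$$
Integrate against $dm$. Use (4.1) with $j=1$, followed by the first estimate of Lemma 3 for $\sigma$. ∎

**Corollary 9.** *Let $f$, $F$ and $F_n$ be nonzero elements of $\mathcal A$.*

1. *$[f]=M(\rho_f)=[G_{\rho_f}]$. Moreover, $[F]\subset[f]$ if and only if $\rho_F\le\rho_f$.*
2. *$\|G_{\rho_f}\|\asymp1$, and $k_{\rho_f}=\infty$ a.e. on $\mathbb T$.*
3. *If $[F_1]\subset[F_2]\subset\cdots$, then $\rho=\lim\rho_{F_n}$ is a density, and $\overline{\bigcup_n[F_n]}=M(\rho)=[G_\rho]$.*

*Proof.* (1) Lemma 7, Proposition 8 and Corollary 6 give
$$[f]\subset M(\rho_f)\subset[G_{\rho_f}]\subset[f].$$
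The second assertion now follows from the definition of $M(\rho_f)$.

(2) Write $\rho=\rho_f$ and $G=G_\rho$. Then $G\in M(\rho)$ and $W_G/\rho=e^{-\psi_\rho}$. By Lemma 7(3), $\langle e^{-k_\rho}\rangle_r\to0$, so $k_\rho=\infty$ a.e. By Lemma 7(2) and (2.1),
$$1\lesssim\langle e^{-\psi_\rho}\rangle_{1/2}\lesssim\|G\|^p.$$
The upper bound is in Proposition 4.

(3) The densities $\rho_{F_n}$ increase and are bounded by $\beta$. Let $N$ be the closure of the union. By Lemma 5, $\rho$ is a density and $G_\rho\in N$. Therefore $N\subset M(\rho)\subset[G_\rho]\subset N$. ∎

## 5. Proofs of Theorems A and B

The index hypothesis enters only through the following lemma. For Banach spaces it is due to Richter [Ri]. We include a proof valid for all $p$.

**Lemma 10.** *Let $M$ have index one, and suppose that $\lambda\in\mathbb D$ is not a common zero of $M$. If $f\in M$ and $f(\lambda)=0$, then $f/(z-\lambda)\in M$.*

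*Proof.* Choose $f_0\in M$ with the least possible order of vanishing at $0$. The kernel of the continuous functional $f\mapsto(f/f_0)(0)$ on $M$ contains $zM$. Both have codimension one, so they are equal. Multiplication by $z$ is bounded below on $\mathcal A$. Hence
$$Rf=\big(f-(f/f_0)(0)f_0\big)/z$$
defines a bounded operator on $M$.

For small $\lambda$, the series $h=\sum_{n\ge0}\lambda^nR^{n+1}f$ converges in $M$ and satisfies $h=R(f+\lambda h)$. Thus $(z-\lambda)h=f-cf_0$ for a constant $c$. If $f(\lambda)=0\ne f_0(\lambda)$, then $c=0$. This proves the lemma for all small $\lambda\ne0$.

For arbitrary $f,F\in M$, put
$$T_\lambda(z)=\frac{f(z)F(\lambda)-F(z)f(\lambda)}{z-\lambda}.$$
This function is jointly holomorphic in $(z,\lambda)$. For $|\lambda|\le s<1$, it is bounded by a constant multiple of $\mathbf 1_{\{|z|\le(1+s)/2\}}+|f|+|F|$. By Cauchy's estimates, its Taylor series $\sum\lambda^nt_n$ converges in $\mathcal A$ for $|\lambda|<1$.

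We have shown that $T_\lambda\in M$ for small $\lambda\neq0$. By induction,
$$t_n=\lim_{\lambda\to0}\lambda^{-n}\Big(T_\lambda-\sum_{i<n}\lambda^it_i\Big)\in M.$$
So $T_\lambda\in M$ for every $\lambda\in\mathbb D$. Finally, choose $F$ with $F(\lambda)\ne0$. ∎

**Proposition 11.** *If $M$ has index one and $f_1,f_2\in M$, then there is $F\in M$ with $f_1,f_2\in[F]$.*

*Proof.* We may assume that $f_1$ and $f_2$ are linearly independent. Write $f_j=ha_j$, where $h,a_1,a_2$ are holomorphic and $a_1,a_2$ have no common zero. For $\xi\in\mathbb T$ put
$$a^\xi=a_1-\xi a_2,\qquad f^\xi=f_1-\xi f_2=ha^\xi .$$

For all but countably many $\xi$, the functions $a^\xi$ and $h$ have no common zero. Fix such a $\xi$. No zero of $a^\xi$ is a common zero of $M$. By Lemma 10, we can divide these zeros out of $f^\xi$ one at a time without leaving $M$. The resulting functions generate an increasing sequence of subspaces, which we take to be eventually constant if there are only finitely many zeros.

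Corollary 9(3) now gives a density $\rho^\xi$ with
$$f^\xi\in M(\rho^\xi)=[G_{\rho^\xi}]\subset M .$$
Every zero of $a^\xi$ is eventually removed, so $Z(\rho^\xi)$ is contained in the zero sequence of $h$. In particular, $f_1$ and $f_2$ vanish on $Z(\rho^\xi)$. We claim that $f_1,f_2\in M(\rho^\xi)$ for almost every $\xi$.

Put $W=2^p(W_{f_1}+W_{f_2})$, so that $W_{f^\xi}\le W$. Lemma 7(2), applied to $f^\xi$, gives for $j=1,2$
$$\frac{W_{f_j}}{\rho^\xi}=\Big|\frac{a_j}{a^\xi}\Big|^p\frac{W_{f^\xi}}{\rho^\xi}\le Y_\xi:=e\Big(\frac{|a_1|+|a_2|}{|a_1-\xi a_2|}\Big)^p\,\Gamma W .$$
Let $\varepsilon=\min(1,1/(2p))$. The integrals $\int_{\mathbb T}|1-c\xi|^{-p\varepsilon}|d\xi|$ are bounded uniformly for $|c|\le1$. By Fubini's theorem, Jensen's inequality and (2.1),
$$\int_{\mathbb T}\langle Y_\xi^\varepsilon\rangle_r\,|d\xi|\lesssim\langle(\Gamma W)^\varepsilon\rangle_r\le\langle\Gamma W\rangle_r^\varepsilon\longrightarrow0.$$
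By Fatou's lemma, $\liminf_{r\to1}\langle Y_\xi^\varepsilon\rangle_r=0$ for almost every $\xi$. Lemma 7(4) now proves the claim. Take $F=G_{\rho^\xi}$ for one such $\xi$. ∎

**Proof of Theorem A.** Let $(f_n)$ be a dense sequence of nonzero elements of $M$. Put $F_1=f_1$. By Proposition 11, choose $F_{n+1}\in M$ with $F_n,f_{n+1}\in[F_{n+1}]$. The subspaces $[F_n]$ increase, and their union is dense in $M$. By Corollary 9(3), $M$ is singly generated. ∎

**Proof of Theorem B.** Write $M=[f]$, and put $\rho_M=\rho_f$ and $G_M=G_{\rho_M}$. By Corollary 9, $\rho_M$ does not depend on the choice of $f$, the function $G_M$ generates $M$, $\|G_M\|\asymp1$, and (1) holds. Parts (2) and (3) are Proposition 8.

The whole space $\mathcal A$ has index one and no common zeros. So $G_{\mathcal A}$ is zero-free, and $\rho_{\mathcal A}$ is the largest of the densities $\rho_f$.

Suppose that $w$ is radial with $\int w\,dA=1$. Then $\rho_{\mathcal A}$ is radial by maximality. So $\log|G_{\mathcal A}|$ is radial and harmonic. Hence $G_{\mathcal A}$ is a constant of modulus $\asymp1$, and (3) with $N=\mathcal A$ gives the inequality in (4).

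Finally, choose polynomials $P_n$ with $P_nf\to G_{[f]}$. That inequality gives $P_nf/G_{[f]}\to1$. Since $[1]=\mathcal A$, the function $f/G_{[f]}$ is cyclic. ∎

## 6. Spectral synthesis

**Proof of Theorem C(1).** Suppose that $\{0\}\ne I(Z)\subset M$. Let $Z'$ be the sequence of common zeros of $M$, and put $N=I(Z')\supset M$. Both $G_M$ and $G_N$ have zero sequence $Z'$, so $\Theta=G_N/G_M$ is holomorphic.

By Theorem B(3), multiplication by $\Theta$ maps $I(Z)$ into itself, with $\|\Theta F\|\le C\|F\|$. Hence $\|\Theta^nF\|\le C^n\|F\|$ for all $n$. Point evaluations are continuous, so $|\Theta|\le C$. Thus $G_N=\Theta G_M\in M$, and $M=N$. ∎

For part (2) we need to know that $\rho_f$ is insensitive to boundary errors that are bounded in $L^2$. This is a consequence of the infinite boundary data.

**Lemma 12.** *Let $\rho=\rho_f$ and let $s_n\to1$, $s_n<1$. Let $d_n\ge0$ be continuous near $\overline{\mathbb D}_{s_n}$, with*
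$$Ld_n\ge\rho(1-e^{-d_n})\ \text{ on }\{d_n>0\},\qquad \sup_n\langle d_n^2\rangle_{s_n}=\Lambda<\infty .$$
*Then $d_n\to0$ locally uniformly.*

*Proof.* Fix $S,t>0$. Put $T=te^S$ and $\delta=U_{f,T}-U_{f,t}\ge0$. Then
$$\delta\ge S-T\,\Gamma W_f,\qquad L\delta=\rho_{f,T}(1-e^{-\delta})\le\rho(1-e^{-\delta}).$$
By (P), $(d_n-\delta)^+$ is subharmonic. For $s<s_n$ it follows that
$$\langle d_n\rangle_s\le\langle\delta\rangle_s+\langle(d_n-\delta)^+\rangle_{s_n}\le\langle\delta\rangle_s+\Lambda/S+T\langle\Gamma W_f\rangle_{s_n}.$$
Hence $\limsup_n\langle d_n\rangle_s\le\langle\delta\rangle_s+\Lambda/S$.

As $t\to\infty$, the functions $U_{f,t}$ increase, off the zeros of $f$, to the continuous function $\log(\rho/W_f)$. So $\langle\delta\rangle_s\to0$. Letting $t\to\infty$ and then $S\to\infty$ gives $\langle d_n\rangle_s\to0$ for every $s\in(0,1)$. Since each $d_n$ is nonnegative and subharmonic, the lemma follows. ∎

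**Proof of Theorem C(2).** Put $\rho=\rho_M$, $\rho_0=\rho_{\mathcal A}>0$, $Z=Z(\rho)$ and $v=\log(\rho/\rho_0)\le0$. Writing $\delta_Z$ for the counting measure of $Z$, we have
$$Lv=\rho_0(e^v-1)+\tfrac p2\delta_Z .$$
Fix $r\in(1/2,1)$ such that $Z$ does not meet the circle $|z|=r$.

*Step 1: sweeping onto the circle.* Choose $c>0$ with $c\log r\le\min_{|z|=r}v$. For $r<R<1$, use (E) to solve $Lv_R=\rho_0(e^{v_R}-1)$ on $r<|z|<R$, with boundary values $v$ on the inner circle and $0$ on the outer one. By the maximum principle,
$$\max(v,c\log|z|)\le v_R\le0,$$
and $v_R$ decreases as $R$ increases.

The limit $\tilde v$ solves the same equation on $r<|z|<1$ and is $O(y)$ near $\mathbb T$. Since $v\le\tilde v\le v_R$, it takes the values $v$ continuously on $|z|=r$. Set $\tilde v=v$ on $\overline{\mathbb D}_r$. By (P), the nonnegative function $\tilde v-v$ is subharmonic near $|z|=r$. Therefore
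$$L\tilde v=\rho_0(e^{\tilde v}-1)+\tfrac p2\delta_{Z\cap\mathbb D_r}+\nu$$
for a finite measure $\nu\ge0$ on $|z|=r$.

*Step 2: replacing $\nu$ by atoms.* Parametrize the circle by $\theta\in[0,2\pi)$. For each integer $j\ge1$ with $jp/2<\|\nu\|$, place a point $b_j$ at the least $\theta$ for which $\nu([0,\theta])\ge jp/2$. The measure $\eta=\frac p2\sum_j\delta_{b_j}-\nu$ satisfies $|\eta([0,\theta])|\le p/2$ for all $\theta$. Integration by parts and Parseval's identity give
$$\sum_{n\in\mathbb Z}\frac{|\hat\eta(n)|^2}{1+n^2}\lesssim1 .$$

Put $E=-\int g(\cdot,a)\,d\eta(a)$, so that $LE=\eta$. The Fourier coefficients of $\theta\mapsto g(se^{i\theta},r)$ are
$$g_0=-2\log\max(r,s),\qquad g_n=\frac1{|n|}\bigg[\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^{|n|}-(rs)^{|n|}\bigg]\quad(n\neq0).$$
Let $\ell(s)=\min(1,\log s/\log r)$. Then $g_0\le2\ell(s)$ and $0\le|n|g_n\le\ell(s)$. For $s>r$, the last bound follows from $|n|g_n=2r^{|n|}\sinh(|n|\log\frac1s)$ and the convexity of $\sinh$. Hence
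$$\langle E^2\rangle_s\lesssim\ell(s)^2,\qquad\int E^2\,d\tau\lesssim\frac1{1-r}. \tag{6.1}$$

*Step 3: an energy estimate.* Let $Z_r$ consist of $Z\cap\mathbb D_r$ and the points $b_j$. Let $B$ be the finite Blaschke product with these zeros. Then $I(Z_r)=B\mathcal A=[BG_{\mathcal A}]$. By Lemma 2 and Theorem B(1), the density $\sigma_r=\rho_{I(Z_r)}$ satisfies
$$|B|^p\rho_0\le\sigma_r\le\rho_0 .$$
Put $v_B=\log(\sigma_r/\rho_0)$, $d=v_B-\tilde v$ and $H=d-E$. The singular terms in $LH$ cancel, leaving
$$LH=\rho_0(e^{v_B}-e^{\tilde v})=\vartheta\,(H+E)$$
for a measurable function $\vartheta$ with $0\le\vartheta\le\beta$.

The middle expression is bounded, so $H\in C^1\cap W^{2,2}_{\rm loc}$. Near $\mathbb T$, both $H$ and $LH$ are $O(y)$, with constants depending on $r$ and $M$. The interior gradient estimate then gives $\nabla H=O(1)$ there. So the boundary term in Green's formula vanishes, and
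$$\int|\nabla H|^2dA=-4\int\vartheta H(H+E)\,d\tau\le\beta\int E^2\,d\tau\lesssim\frac1{1-r}.$$
Since $H=0$ on $\mathbb T$, the Cauchy–Schwarz inequality along radii gives $\langle H^2\rangle_{r^2}\lesssim1$. Together with (6.1), this yields
$$\langle d^2\rangle_{r^2}\lesssim1, \tag{6.2}$$
uniformly in $r$.

*Step 4: passing to the limit.* In $\mathbb D_r$, the function $d=\log(\sigma_r/\rho)$ is continuous and satisfies $Ld=\rho(e^d-1)$. Hence $L|d|\ge\rho(1-e^{-|d|})$ wherever $d\ne0$.

Choose radii $r_n\to1$ as above, and put $Z_n=Z_{r_n}$. By (6.2) and Lemma 12, $\sigma_{r_n}\to\rho$ pointwise. By Corollary 9(2) and Lemma 5, $G_{I(Z_n)}\to G_M$ in $\mathcal A$ after normalization. Polynomial multiples of $G_M$ are dense in $M$. So $\operatorname{dist}(F,I(Z_n))\to0$ for every $F\in M$.

Finally, let $F_n\in I(Z_n)$ be bounded in norm, and suppose that a subsequence converges locally uniformly to $F\not\equiv0$. Then $F\in\mathcal A$, and $F$ vanishes on $Z$. By Lemma 7(2) and (2.1),
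$$\langle W_{F_n}/\sigma_{r_n}\rangle_s\lesssim\|F_n\|^p\qquad(s\ge1/2).$$
By Fatou's lemma, the means $\langle W_F/\rho\rangle_s$ are bounded for $s\ge1/2$.

The function $d_*=\log^+(\rho_{F,t}/\rho)$ satisfies $d_*^2\le tW_F/\rho$, and $Ld_*=\rho(e^{d_*}-1)$ on $\{d_*>0\}$. Lemma 12, applied to the constant sequence $d_*$, gives $d_*=0$. This holds for every $t$, so $\rho_F\le\rho$ and $F\in M$. ∎

## 7. Complements

**Cyclic vectors.** For $A^p_\alpha$ we have $\rho_{\mathcal A}\equiv\alpha+1$. Indeed, for an automorphism $\varphi$ of $\mathbb D$, the map $f\mapsto(f\circ\varphi)(\varphi')^{(\alpha+1)/p}$ is a bijection of $A^p_\alpha$. It replaces $W_f$ by $W_f\circ\varphi$, and hence $\rho_f$ by $\rho_f\circ\varphi$. So $\rho_{\mathcal A}$ is constant, and the equation $L\log\rho_{\mathcal A}=\rho_{\mathcal A}-(\alpha+1)$ determines its value. Consequently, *$f$ is cyclic in $A^p_\alpha$ if and only if $\rho_f\equiv\alpha+1$.*

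**Zero sets.** By Lemma 2 and Proposition 4, the zeros of a holomorphic function $h\not\equiv0$ form the zero sequence of a function in $\mathcal A$ if and only if (2.2) has a solution. For $A^2_1$ this is Kraus's theorem [K].

**Doubling weights.** Let $\omega\ge0$ be an integrable radial weight whose tail $\hat\omega(r)=\int_r^1\omega$ satisfies $0<\hat\omega(r)\le c\,\hat\omega(\frac{1+r}2)$. Choose $\alpha$ with $2^{\alpha+1}>c$, and put
$$\omega_n=\int_{1-2^{-n}}^{1-2^{-n-1}}\omega,\qquad w=y^\alpha\Big(1+\sum_{n\ge0}2^{n(\alpha+1)}\omega_n|z|^{2^n-1}\Big).$$
Sums of log-subharmonic functions are log-subharmonic, so $w$ is admissible. Doubling gives $\omega_n\le c^{\,j-n}\hat\omega(1-2^{-j})$ for $n<j$. Hence, with constants depending on $\omega$,
$$\hat w(1-2^{-j})\asymp2^{-j(\alpha+1)}+\sum_n\omega_n\min\big(1,2^{(n-j)(\alpha+1)}\big)\asymp\hat\omega(1-2^{-j}).$$
Since $\langle|f|^p\rangle_r$ increases with $r$, the norms of $A^p(\omega)$ and $A^p(w)$ are equivalent. Theorems A–C therefore carry over to $A^p(\omega)$.

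**Higher index.** The proofs are specific to index one. They do not decide whether a subspace of finite index $n\ge2$ is generated by $n$ functions.
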